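\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.45cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnonum}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbW}{\mathbb{W}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\fpb}{\overline{\mathbb{F}}_p}
\newcommand{\s}{\mathrm{S}}
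\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{Mod-$p$ Weil representations of metaplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, $F$ a finite extension of $\bbQ_p$, and $n\geq 2$. We determine when the metaplectic double cover of $\mathrm{Sp}_{2n}(F)$ has a mod-$p$ Weil representation, by which we mean an admissible genuine representation over $\fpb$ with the same Gelfand--Kirillov dimension $n[F:\bbQ_p]$ as the complex Weil representation. It has one if and only if $[F:\bbQ_p]$ is even. In that case we construct one explicitly from a supersingular $p$-divisible group, and show that it is the sum of two irreducible supersingular representations. When $[F:\bbQ_p]$ is odd, every nonzero admissible genuine representation has dimension at least $(2n-1)[F:\bbQ_p]$.
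\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $p$ be an odd prime, $F$ an extension of $\bbQ_p$ of finite degree $d$, and $\tG$ the metaplectic double cover of $G=\mathrm{Sp}_{2n}(F)$. The complex representation theory of $\tG$ is organized around the Weil representation, which is the kernel of the theta correspondence. This representation is unusually small: its invariants under the congruence subgroup of level $p^m$ have dimension of order $p^{mnd}$. It is built from an additive character of $F$, and the construction extends to coefficient fields of characteristic $\ell\neq p$ (see \cite{Trias}). It breaks down over $\fpb$, where every smooth additive character is trivial.

Kozio\l\ and Peskin \cite{KP} classified the irreducible admissible genuine mod-$p$ representations of $\tG$ in terms of supersingular ones, with a possible mod-$p$ theta correspondence as one of their motivations. No candidate for a Weil representation is visible in their classification. Even for $n=1$, all genuine principal series are irreducible \cite{Peskin}. The supersingular representations are left undescribed. Witthaus \cite{Witthaus} has studied the double cover of $\mathrm{GL}_2(\bbQ_p)$, while the general existence theorem of \cite{HKV} concerns linear groups and is not explicit.

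In another direction, Shin \cite{Shin} constructed Weil representations in characteristic $p$ by replacing the additive character with the Cartier pairing of a $p$-divisible group. As noted in \cite[\S1.1]{KP}, these are in general not representations of $\tG$. This leaves open the first question that a mod-$p$ theta correspondence has to face: does $\tG$ have a mod-$p$ Weil representation at all?

\subsection{Main results}
From now on, representations are smooth and have coefficients in $k=\fpb$. If $\pi\neq0$ is admissible, its invariants under the congruence subgroup of level $p^m$ have dimension of order $p^{m\delta}$ for an integer $\delta=\Dim\pi$, the \emph{Gelfand--Kirillov dimension}. The answer to the question depends on the parity of $d$.

\begin{thmnonum}[Corollary \ref{parity}]
Let $n\geq2$. The group $\tG$ has a nonzero admissible genuine representation of Gelfand--Kirillov dimension at most $nd$ if and only if $d$ is even.
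\end{thmnonum}

Both directions have more precise forms. For even $d$, put $\rho=nd/2$. The space of our representation is
$$\omega=\bigoplus_{\alpha\in\bbZ[1/p]_{>0}^{\rho}}k\cdot x_1^{-\alpha_1}\cdots x_\rho^{-\alpha_\rho},$$
the top local cohomology of a perfect power series ring. It plays the role of the Schwartz space in a Schr\"odinger model.

\begin{thmnonum}[Theorem \ref{weil}]
Let $d$ be even and $n\geq1$. Then $\omega$ is a genuine representation of $\tG$, normalizing an irreducible action of a Heisenberg group. Its even and odd parts $\omega^{\pm}$ are irreducible, admissible and supersingular, and have Gelfand--Kirillov dimension $nd$. They remain irreducible on restriction to a Borel subgroup.
\end{thmnonum}

To our knowledge, these are the first explicit genuine supersingular representations of $\tG$ for $n\geq2$. The second theorem shows that they are as small as possible, and that nothing comparable exists in odd degree.

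\begin{thmnonum}[Theorem \ref{gap}]
Let $\pi$ be an infinite-dimensional admissible representation of $\tG$. Either $\Dim\pi\geq(2n-1)d$, or else $d$ is even and $\Dim\pi=nd$.
\end{thmnonum}

For comparison, Ardakov--Wadsley \cite{AW} proved the lower bound $n$ for $p$-adic Banach representations of $\mathrm{Sp}_{2n}(\bbZ_p)$. In characteristic $p$, Timmins \cite{Timmins} excluded dimension one when $F\neq\bbQ_p$, and \cite{ZH} determines the dimension in rank one under a Casimir annihilation condition.

\subsection{Techniques}
The parity condition has the same origin in both theorems. Characters of $F$ with values in a perfect valued field of characteristic $p$ are the sections of a line bundle of degree $d$ on the Fargues--Fontaine curve of $F$. In a Weil representation, the long root subgroups should act through \emph{squares}. The line bundle has a square root exactly when $d$ is even.

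For even $d$, the sections of the square root form the universal cover of a supersingular $p$-divisible group. In \S\ref{sec:weil} we apply to it the Stone--von Neumann formalism of Mumford, Moret-Bailly \cite{MB} and Shin \cite{Shin}. What is new there is the choice of group, the identification of the cocycle with the metaplectic one, and the proofs of admissibility and irreducibility. The last of these presents $\omega$ as a quotient of a field of series, an idea familiar from Colmez's work \cite{Colmez}.

In \S\ref{sec:lower} we attach to an admissible representation a character of the Lie algebra, and bound the dimension from below by the size of its coadjoint orbit. Passing to deep congruence subgroups by means of $p^m$-th powers goes back to Chai \cite{Chai} and Ardakov \cite{Ardakov}. For a small representation, the character must be a symmetric matrix of rank one, as in Howe's theory of rank \cite{Howe}. Counting the parameters of such matrices gives the parity obstruction. We assemble the results in \S\ref{sec:main}.

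\section{Notation and Preliminary Results}

Let $\cO$ be the ring of integers of $F$, $\varpi$ a uniformizer, $q=p^f$ the order of the residue field, and $e=d/f$. We write $\bbW$ for Witt vectors, and $\breve F$ for the completed maximal unramified extension of $F$.

\subsection{Groups and dimension}\label{groups}
Let $K=\mathrm{Sp}_{2n}(\cO)$, and let $K_m$ be the kernel of reduction modulo $p^m$. The cover $\tG$ splits uniquely over $K$ and over unipotent subgroups \cite[\S2.3]{KP}. We identify the Levi factor and the unipotent radical of the Siegel parabolic subgroup with $\mathrm{GL}_n(F)$ and with the group $N_\s$ of symmetric matrices. The kernel of a finite-dimensional representation of $\tG$ is open and normal, so it contains all root subgroups and equals $\tG$. Nonzero genuine representations are therefore infinite-dimensional.

Put $L=p^2\mathfrak{sp}_{2n}(\cO)$, with $\bbZ_p$-basis $\ell_1,\ldots,\ell_D$. Put $H=\exp L=K_2$ and $H_m=\exp(p^mL)$. Let $\fm$ be the maximal ideal of $\Lambda=k[\![H]\!]$. Then $\gr\Lambda=k[X_1,\ldots,X_D]$, where $X_i$ is the symbol of $\exp(\ell_i)-1$ \cite[Theorem 7.24]{DDMS}.

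If $\pi$ is admissible, its dual $M$ is finitely generated over $\Lambda$. The kernel of $\Lambda\to k[H/H_m]$ lies between $\fm^{Dp^m}$ and $\fm^{p^m}$. Hence $\delta=\Dim\pi$ is the Krull dimension of $\gr M$, and $\dim_kM/\fm^jM$ has order $j^\delta$.

\subsection{Period rings}\label{periods}
The letter $C$ denotes a complete algebraically closed field containing $k$, with a nontrivial real valuation $\val$. For $E=\bbQ_p$ or $F$, with uniformizer $\varpi_E$, let $\bB_E^b$ be the ring of series $\sum_{i\gg-\infty}\varpi_E^i[c_i]$ with $(c_i)$ bounded in $C$. For $\kappa>0$ put
$$w_\kappa\Big(\sum\varpi_E^i[c_i]\Big)=\min_i(\val c_i+i\kappa).$$
Let $\bB_E$ be the completion of $\bB^b_E$ with respect to all the $w_\kappa$. Write $\bB=\bB_{\bbQ_p}$, with Frobenius $\varphi$. We use the following results of Fargues--Fontaine \cite[Chapter 1, \S4.4, Theorem 6.2.1]{FF}.

\begin{itemize}
\item[(B1)] Each $w_\kappa$ extends to a valuation on $\bB_E$. On a nonzero element it is finite and continuous in $\kappa$. In particular $\bB_E$ is a domain. The ring $F\otimes_{\bbQ_p}\bB$ is a product of $f$ copies of $\bB_F$, permuted cyclically by $\varphi$.
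\item[(B2)] The map $z\mapsto\log[z]$ is a $\bbQ_p$-linear isomorphism $1+\fm_C\to\bB^{\varphi=p}$.
\item[(B3)] Put $\bP_j=\bP_j(C)=\bB_F^{\varphi^f=\varpi^j}$. Then $\bP_0=F$. For $j\geq1$, every nonzero element of $\bP_j$ is a product of $j$ elements of $\bP_1$, uniquely up to order and factors in $F^\times$.
\end{itemize}

\subsection{$p$-divisible groups}
The \emph{universal cover} of a $p$-divisible group $\Sigma$ over $k$ is the functor $\varprojlim_p\Sigma$ on $k$-algebras. If $\Sigma$ is connected, this is a formal scheme whose ring of functions is the completed perfection of $\sO(\Sigma)$ \cite[\S3.1]{SW}. A \emph{lattice} in it is the Tate module of a $p$-divisible group quasi-isogenous to $\Sigma$. Any two lattices are commensurable, and the quotient of two nested lattices is a finite group scheme. The universal covers of $\Sigma$ and of its dual are paired into $\bbG_m$ by Cartier duality. The annihilator $T^\perp$ of a lattice $T$ is a lattice, and $T^\perp/T'^\perp$ is the Cartier dual of $T'/T$ when $T\subset T'$.

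\begin{lemma}\label{Vj}
For $1\leq j\leq d$ there is an isoclinic $p$-divisible group over $k$, of height $d$ and dimension $j$, whose universal cover $V_j$ carries an action of $F$ with the following properties.
\begin{enumerate}
\item We have $V_j(\cO_C)=\bP_j(C)$, naturally in $C$.
\item We have $V_d=\Hom(F,\mu_{p^\infty})$, so that $\bP_d$ is the group of continuous characters $F\to1+\fm_C$. For $j<d$, the functors $V_j$ and $V_{d-j}$ are in Cartier duality, by a pairing $\psi$ such that the product $vv'\in\bP_d$ is the character $b\mapsto\psi(bv,v')$.
\item There are elements $n_i\in\breve F$ of valuation $i$ and functions $a_i\in\sO(V_j)$, for $i\in\bbZ$, such that
$$v=\sum_{i\in\bbZ}n_i[a_i(v)]\quad(v\in\bP_j),\qquad n_{i+e}=pn_i,\qquad a_{i-j}=a_i^q.$$
The ring $\sO(V_j)$ is the $(a_0,\ldots,a_{j-1})$-adic completion of $k[a_0^{1/p^\infty},\ldots,a_{j-1}^{1/p^\infty}]$.
\end{enumerate}
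\end{lemma}

\begin{proof}
Normalize the covariant isocrystal $N$ of a $p$-divisible group so that the $\cO_C$-points of the universal cover are the Frobenius invariants in $N\otimes\bB$ (\cite[\S4.4]{FF}, \cite[Theorem A]{SW}). Let $N_j=F\otimes_{\bbQ_p}\breve\bbQ_p=\breve F^{\,f}$, with Frobenius $(\varpi^{-j},1,\ldots,1)\varphi$. It has slope $-j/d$, so it comes from a $p$-divisible group of height $d$ and dimension $j$. Projection to one factor gives (1).

An $F$-isocrystal of rank one is determined by its slope. Hence $N_d\cong(F\otimes\breve\bbQ_p,p^{-1}\varphi)$, which the trace identifies with the isocrystal of $\Hom(\cO,\mu_{p^\infty})$. Multiplication $N_j\times N_{d-j}\to N_d$, followed by the trace, identifies $N_{d-j}$ with the isocrystal of the dual group. A point of a universal cover is a quasi-homomorphism from $\bbQ_p/\bbZ_p$, and the Cartier pairing is the composition $\bbQ_p/\bbZ_p\to\Sigma\to\mu_{p^\infty}$. So (2) follows from functoriality.

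For (3), put $t=\gcd(e,j)$ and $\tau=\varpi^{-j}\varphi^f$. By Lang's theorem there is a unit $n_0\in\breve F$ fixed by $p^{j/t}\tau^{e/t}$. Put $n_l=\varpi^ln_0$ for $0\leq l<t$. The rules $n_{i+e}=pn_i$ and $n_{i-j}=\tau n_i$ then define all the $n_i$ consistently. In the basis $n_0,\ldots,n_{e-1}$ of $\bB_F$ over $\bB$, the first $t$ coordinates identify $\bP_j$ with $(\bB^{\varphi^h=p^s})^t$, where $s=j/t$ and $h=d/t$.

By \cite[\S\S4.2--4.4]{FF}, for $1\leq s\leq h$ the elements of $\bB^{\varphi^h=p^s}$ are uniquely the series $\sum_{m\in\bbZ}p^m[z_m]$ with $z_m\in\fm_C$ and $z_{m-s}=z_m^{p^h}$. Moreover $z_0,\ldots,z_{s-1}$ are coordinates on the universal cover of the corresponding formal group. Substituting these expansions gives (3).
\end{proof}

Since $n_i$ is $\varpi^i$ times a unit, the expansion in (3) satisfies
\begin{equation}\label{gauss}
w_\kappa(v)=\min_i\big(\val a_i(v)+i\kappa\big).
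\end{equation}

\section{The Weil representation}\label{sec:weil}

In this section $d=2r$ is even. Put $V=V_r$. Its finite subquotients are local with local dual, since $V$ has slope $1/2$. By Lemma \ref{Vj}(2), the pairing $\psi:V\times V\to\bbG_m$ is symmetric and satisfies $\psi(bv,v')=\psi(v,bv')$ for $b\in F$. These identities can be checked on $\cO_C$-points, because $\sO(V\times V)$ embeds in a valued field.

\subsection{Construction}
Put $X=V^n$, and extend $\psi$ to $X$ by taking the product over the coordinates. Put $W=X\times X=V\otimes_FF^{2n}$. The group $G$ acts on $W$ and preserves the alternating pairing
$$\langle(v,v'),(u,u')\rangle=\psi(v,u')\,\psi(u,v')^{-1}.$$
It therefore acts on the group functor $\Heis(W)=W\times\bbG_m$, with law $(w,z)(w',z')=(w+w',zz'\langle w,w'/2\rangle)$. We call a lattice $\cT\subset W$ \emph{isotropic} if $\cT\subset\cT^\perp$. It is then a subgroup of $\Heis(W)$.

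We recall the Stone--von Neumann theorem for finite group schemes \cite[Chapter V, \S2]{MB}. Let $A$ be a finite commutative $k$-group scheme of odd order with a perfect alternating pairing. Then $\Heis(A)$ has a unique irreducible representation on which $\bbG_m$ acts by the standard character, and its dimension is $|A|^{1/2}$. Its invariants under an isotropic subgroup $A'$ form the corresponding representation of $\Heis(A'^\perp/A')$.

Put $R=\sO(X)$ and $\rho=nr$. Let
$$\omega=H^\rho(R)=\varinjlim_TH^\rho(\sO(X/T))$$
be the top local cohomology at the origin. Here $T$ runs over the lattices in $X$, so that $X/T$ is a formal Lie group of dimension $\rho$. For a $k$-algebra $S$, translation by $v\in X(S)$ is a continuous automorphism of $R\widehat\otimes S$, so it acts on $\omega\otimes S$. We let $(v,v')\in W(S)$ act by
$$\phi(\,\cdot\,)\longmapsto\psi(\,\cdot\,+v/2,v')\,\phi(\,\cdot\,+v).$$
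This defines a representation of $\Heis(W)$ on $\omega$. For $b\in N_\s$, put $Q_b(v)=\psi(v,bv/2)$, a unit of $R$.

\begin{propn}\label{svn}\hfill
\begin{enumerate}
\item The space $\omega$ is the union of the $\omega^\cT$ for isotropic lattices $\cT$, and $\omega^\cT$ is the irreducible representation of $\Heis(\cT^\perp/\cT)$.
\item Each $g\in G$ is implemented on $\omega$ by an invertible operator, unique up to $k^\times$.
\item The elements of $\mathrm{GL}_n(F)$ are implemented by their natural action on $H^\rho(R)$, and those of $N_\s$ by multiplication by the $Q_b$.
\end{enumerate}
\end{propn}

\begin{proof}
(1) Suppose first that $\cT=T\times T'$. By faithfully flat descent, the invariants of the translations by $T$ are $H^\rho(\sO(X/T))$. This is the injective hull of $k$ over $\sO(X/T)$. The invariants of $T'$ are the vectors killed by the ideal of $T'^\perp$. Hence, up to a twist by the socle of $H^\rho(\sO(X/T))$,
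\begin{equation}\label{matlis}
\omega^{T\times T'}\cong\sO(T'^\perp/T)^*.
\end{equation}
This space has dimension $|\cT^\perp/\cT|^{1/2}$, so it is irreducible. Such lattices are cofinal, and their invariants exhaust $\omega$. The general case follows from the last statement recalled above.

(2) The twist $\omega^g$ of $\omega$ by $g$ also satisfies (1). For each $\cT$, the intertwiners $\omega^\cT\to(\omega^g)^\cT$ form a line, and restriction from $\cT'\subset\cT$ to $\cT$ is a bijection between these lines. Pass to the limit.

(3) The first claim is clear. For the second, $Q_b^{-1}\circ(v,v')\circ Q_b=(v,v'+bv)$.
\end{proof}

\subsection{The cocycle}
The operators of Proposition \ref{svn} form a central extension $\widehat G$ of $G$ by $k^\times$.

\begin{propn}\label{cocycle}
The extension $\widehat G$ is the pushout of $\tG$ along $\{\pm1\}\subset k^\times$. The resulting action of $\tG$ on $\omega$ is smooth and genuine.
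\end{propn}

\begin{proof}
Choose a $K$-stable isotropic lattice $\cT$. The dimension of $\omega^\cT$ is a power of $p$, and the $p$-th power map is bijective on $k^\times$. So each $g\in K$ has a unique lift with determinant $1$ on $\omega^\cT$. This splits $\widehat G$ over $K$.

For a $K$-stable lattice $\cT'\subset\cT$, some $K_m$ acts trivially on $\cT'^\perp/\cT'$. It acts by scalars on $\omega^{\cT'}$, hence trivially by our normalization. Thus $K$ acts smoothly. Smooth characters of pro-$p$ groups into $k^\times$ are trivial, so any two smooth splittings over a pro-$p$ group agree. It follows that $\widehat G$ is a topological extension by the discrete group $k^\times$. It also follows that our splitting agrees with the canonical lifts of the root subgroups.

By Moore's theorem \cite[Theorem 10.4]{Moore}, such an extension is determined by its Steinberg cocycle $c(a,b)$ on a long root subgroup $\mathrm{SL}_2(F)$. Moreover $c$ is the norm residue symbol followed by a homomorphism $\mu(F)\to k^\times$. It is therefore enough to show that
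\begin{equation}\label{symbol}
c(u,\varpi)=\bar u^{(q-1)/2}\qquad(u\in\mu_{q-1}(F)).
\end{equation}
Since $\omega$ is the tensor product of $n$ copies of the representation for $n=1$, we may assume that $n=1$.

Choose an $\cO$-stable lattice $T\subset V$ with $T\subset T^\perp$. The lattice $T\times T$ is stable under $K$. The lattice $T\times\varpi T$ is stable under the conjugate $K'$ of $K$ by $\mathrm{diag}(1,\varpi)$, and determinants define a splitting over $K'$ as before. Write $h(a)$ for Steinberg's lift of $\mathrm{diag}(a,a^{-1})$, a product of lifts of unipotent elements. The two splittings send $\mathrm{diag}(u,u^{-1})$ to $h(u)$ and to $h(u\varpi^{\pm1})h(\varpi^{\pm1})^{-1}$. So they differ by $c(u,\varpi)^{\pm1}$.

For a representation $Y$ of $\mu_{q-1}$ whose dimension is a power of $p$, put $\Delta(Y)=(\det Y)^{1/\dim Y}$. This character is multiplicative in tensor products. By construction, the two splittings differ by $\Delta(\omega^{T\times\varpi T})/\Delta(\omega^{T\times T})$, computed for the natural action of $\mu_{q-1}$.

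Put $A=\varpi^{-1}T^\perp/T^\perp$. The representation $\sO(\varpi^{-1}T^\perp/T)$ has the same composition factors as $\sO(T^\perp/T)\otimes\sO(A)$. By \eqref{matlis}, the ratio above is therefore $\Delta(\sO(A))^{\pm1}$.

The Dieudonn\'e module of $A$ is free of rank one over $\mathbb F_q\otimes_{\mathbb F_p} k$. So $A$ has a stable filtration with $f$ quotients $\alpha_p$, on which $u$ acts by $\bar u,\bar u^p,\ldots,\bar u^{p^{f-1}}$ in some order. The eigenvalues of $u$ on $\sO(A)$ are then the $\bar u^j$ with $0\leq j\leq q-1$. Hence $\Delta(\sO(A))(u)=\bar u^{(q-1)/2}$, which proves \eqref{symbol}.
\end{proof}

\subsection{Admissibility}

\begin{lemma}\label{open}
For $n=1$, the closed ideal $I\subset\sO(V)$ generated by the $Q_b-1$, $b\in\cO$, is open.
\end{lemma}

\begin{proof}
Let $\deg$ be the valuation on $\sO(V)$ given by the least total degree in $a_0,\ldots,a_{r-1}$. Fix $0\leq i<r$, and let $A$ be the completion of $\sO(V)[1/a_i]$ for $\deg$.

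Suppose that $IA\neq A$. Then some bounded multiplicative seminorm on $A$ vanishes on $I$ \cite[Theorem 1.2.1]{Berkovich}. It gives a field $C$ and a nonzero $v\in V(\cO_C)$ with $\psi(bv,v)=1$ for all $b\in\cO$, hence for all $b\in F$. By Lemma \ref{Vj}(2), $v^2=0$ in the domain $\bB_F$, which is absurd.

So $IA=A$. Approximating the coefficients in an expression for $1$ and clearing denominators, we find in $I$ an element $a_i^N+z_i$ with $\deg z_i\geq N+1$. We may take the same $N$ for all $i$. Every monomial of degree $s\geq rN$ is divisible by some $a_i^N$, so it is congruent modulo $I$ to a series of degree at least $s+1$. As $I$ is closed, it contains all series of degree at least $rN$.
\end{proof}

\begin{propn}\label{adm}
The representation $\omega$ is admissible, and $\Dim\omega\leq nd$.
\end{propn}

\begin{proof}
By Lemma \ref{open}, $I$ contains the ideal of some lattice $T\subset V$. We have $Q_{p^{2m}b}(v)=Q_b(p^mv)$. So a vector of $\omega$ fixed by $K_{2m}$ is killed by the ideal of $p^{-m}T$ in the first coordinate of $X$. Equivalently, it is fixed by the lattice $p^mT^\perp$ in the dual coordinate of $W=V^{2n}$.

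Conjugating by the Weyl group gives the same conclusion for all $2n$ coordinates. Thus $\omega^{K_{2m}}\subset\omega^{p^m\cT}$ for large $m$, where $\cT=(T^\perp)^{2n}$. Since $W$ has height $2nd$, Proposition \ref{svn}(1) shows that $\dim\omega^{p^m\cT}$ is a constant multiple of $p^{2mnd}$.
\end{proof}

\subsection{Irreducibility}
Let $x_1,\ldots,x_\rho$ be the coordinates $a_0,\ldots,a_{r-1}$ of the $n$ factors of $X$. Then $\omega$ has the basis $x^{-\alpha}$, $\alpha\in\bbZ[1/p]_{>0}^\rho$. By Lemma \ref{Vj}(3), multiplication by $-1$ on $X$ induces $x_i\mapsto-x_i$. Multiplication by $p^r$ induces the $k$-linear map $\Phi:x^\alpha\mapsto x^{p^d\alpha}$.

Let $\omega^\pm$ be the eigenspaces of $-1$. The operator $-1$ commutes with $\tG$ up to a character, which is trivial because $G$ is perfect. So both eigenspaces are stable under $\tG$.

Give the $x_i$ positive weights which are linearly independent over $\bbQ$. On each factor, choose the weight $\theta_i$ of $a_i$ so close to $q^{-i/r}$ that the sequence $(\theta_i)_{i\in\bbZ}$, extended by $\theta_{i-r}=q\theta_i$, is strictly convex.

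Let $\bbK$ be the field of series $\sum c_\alpha x^\alpha$, $\alpha\in\bbZ[1/p]^\rho$, with finitely many terms of weight below any given bound. It is complete and perfect for the valuation $\val$ given by the least weight, and it contains $R$. The valuation of a nonzero element determines its leading monomial. We write $\bbK=\bbK^+\oplus\bbK^-$ for the decomposition under $-1$. Discarding all monomials that have a nonnegative exponent gives a surjection
$$\res:\bbK\longrightarrow\omega.$$
It is $R$-linear, commutes with $\Phi$ and $-1$, and kills all elements of valuation $\geq0$.

Let $R'\subset R\cap\bbK^+$ be the closure of the span of the $Q_b$, $b\in N_\s$. It is a perfect ring, since $N_\s$ is $p$-divisible.

\begin{lemma}\label{dense}\hfill
\begin{enumerate}
\item For each $i$, some $y_i\in R'$ has leading monomial $x_i^2$.
\item The ring $R'[1/y_1\cdots y_\rho]$ is dense in $\bbK^+$.
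\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the completed algebraic closure of $\bbK$, and let $(v_1,\ldots,v_n)\in\bP_r(C)^n$ be the tautological point of $X$.

(1) Let $v$ be one of the $v_l$, and let $c_m$ be the coordinates of $v^2\in\bP_d$ given by Lemma \ref{Vj}(3). The ring $\sO(V_d)$ is topologically generated by the evaluations at elements of $F$, so $c_m\in R'$. By \eqref{gauss} and strict convexity, $w_\kappa(v)=\theta_i+i\kappa$ for $\kappa$ in an open interval. On that interval,
$$\min_m(\val c_m+m\kappa)=w_\kappa(v^2)=2\theta_i+2i\kappa.$$
Hence $\val c_{2i}=2\theta_i$, and $c_{2i}$ has leading monomial $a_i^2$.

(2) Let $\bbK'\subset\bbK^+$ be the closure of $\Frac R'$, and let $C'\subset C$ be its completed algebraic closure. The products $v_lv_{l'}$ lie in $\bP_d(C')$. Factoring $v_l^2$ over $C'$ and using the uniqueness in (B3) over $C$, we get $v_l\in\bP_r(C')$. Thus $\bbK\subset C'$.

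The absolute Galois group of $\bbK'$ fixes all the $v_lv_{l'}$. So it acts on $(v_1,\ldots,v_n)$ by a sign, and therefore fixes $\bbK^+$. Since $\bbK'$ is complete and perfect, it is the fixed field of this group in $C'$ \cite{Ax}. Hence $\bbK'=\bbK^+$.

It remains to invert a nonzero $s\in R'$. If $s$ has leading monomial $x^\alpha$, then $s^2=cy^\alpha(1-\epsilon)$ with $c\in k^\times$, $\epsilon\in R'[1/y_1\cdots y_\rho]$ and $\val\epsilon>0$. So $s^{-1}=c^{-1}sy^{-\alpha}\sum_j\epsilon^j$ lies in the closure of $R'[1/y_1\cdots y_\rho]$.
\end{proof}

\begin{propn}\label{irred}
Each of $\omega^+$ and $\omega^-$ is irreducible under the group generated by $N_\s$ and $\Phi$.
\end{propn}

\begin{proof}
Fix a sign, and let $\omega'\subset\omega^\pm$ be a nonzero stable subspace. It is an $R'$-module. Lift a nonzero element of $\omega'$ to a finite sum $g\in\bbK^\pm$ of monomials with negative exponents. The coefficients of $g$ lie in a finite field. So some power of $\Phi$ sends $g$ to $g^P$, where $P>1$ is a power of $p$, and $\res(g^{P^j})\in\omega'$ for all $j\geq0$.

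Let $h\in\bbK^\pm$ with $\val h<0$. We must show that $\res h\in\omega'$. Write
$$g^{-2}=cy^\alpha(1+\epsilon),\qquad c\in k^\times,\quad\val\epsilon>0,$$
where all entries of $\alpha$ are positive. Replacing $g$ by $g^{P^j}$ replaces $\epsilon$ by $\epsilon^{P^j}$, so we may assume that $\val\epsilon\geq-\val h$.

Apply Lemma \ref{dense}(2) to $h/g$. We get $s\in R'$ and an exponent $\beta$ with $\val(h-sy^{-\beta}g)\geq0$. Take $j$ so large that $m=(P^j-1)/2$ satisfies $m\alpha\geq\beta$ in each entry. Then
$$c^msy^{m\alpha-\beta}\cdot g^{P^j}=sy^{-\beta}g\,(1+\epsilon)^{-m}.$$
The residue of the left side lies in $\omega'$. The right side differs from $h$ by an element of valuation $\geq0$. Hence $\res h\in\omega'$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $d$ is arbitrary. Let $\pi$ be an infinite-dimensional admissible representation of $\tG$. We keep the notation of \S\ref{groups}, so that $M$ is the dual of $\pi$ and $\delta=\Dim\pi\geq1$.

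\subsection{An order function}
For $\lambda\in\Lambda$, put
$$\ord\lambda=\sup\{j:\lambda\fm^iM\subset\fm^{i+j}M\text{ for all }i\geq0\}.$$
Let $k[L]$ be the group algebra of the abelian group $L$, and define
$$\iota_m:k[L]\longrightarrow\Lambda,\qquad\sum c_\ell[\ell]\longmapsto\sum c_\ell^{p^m}\exp(p^m\ell).$$
We have $H_m/H_{2m}\cong L/p^mL$. So $\iota_m$ is a ring homomorphism modulo the ideal $\fb_m=\ker(\Lambda\to k[H/H_{2m}])$, which lies in $\fm^{p^{2m}}$. Also $\iota_{m+1}(a)=\iota_m(a^p)$. It follows that
$$\nu_m(a)=\min\big(p^{-m}\ord\iota_m(a),\ p^{m-1}\big)$$
is nondecreasing in $m$. Its limit $\nu(a)\in[0,\infty]$ is also the limit of $p^{-m}\ord\iota_m(a)$. The function $\nu$ is invariant under $\Ad H$, and satisfies $\nu([\ell]-1)\geq1$ and
\begin{equation}\label{order}
\nu(a+b)\geq\min(\nu(a),\nu(b)),\qquad\nu(ab)\geq\nu(a)+\nu(b),\qquad\nu(a^p)=p\nu(a).
\end{equation}
The last two conditions imply $\nu(a^j)=j\nu(a)$ for all $j\geq1$.

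\begin{lemma}\label{point}
There are a field $C$ and a $k$-algebra homomorphism $\chi:k[L]\to\cO_C$ such that $\val\chi(a)\geq\nu(a)$ for all $a$. We can arrange that the subfield generated by the image of $\chi$ is nontrivially valued, with residue field of transcendence degree at least $\delta-1$ over $k$.
\end{lemma}

\begin{proof}
After reordering, $X_1,\ldots,X_\delta$ are algebraically independent modulo the annihilator of $\gr M$. Put $z_i=[\ell_i]-1$, and let $S$ be the multiplicative set of nonzero homogeneous polynomials in $z_1,\ldots,z_\delta$. For $P(z)\in S$ and large $m$, the symbol of $\iota_m(P(z))$ is $P(X)^{p^m}$, which acts nontrivially on $\gr M$. So $\nu(P(z))=\deg P$.

We now follow the proof of \cite[Theorem 1.2.1]{Berkovich}. By Zorn's lemma there is a maximal function $\sigma\geq\nu$ that satisfies \eqref{order} and agrees with $\nu$ on $S$. For $c$ with $\sigma(c)<\infty$, put
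$$\sigma_c(a)=\lim_j\big(\sigma(c^ja)-j\sigma(c)\big),$$
an increasing limit. The function $\sigma_c\geq\sigma$ again satisfies \eqref{order}.

If $c\in S$, then $\sigma_c$ agrees with $\nu$ on $S$. So $\sigma_c=\sigma$, and $\sigma(ca)=\sigma(c)+\sigma(a)$ for all $a$. This identity shows in turn that $\sigma_c$ agrees with $\nu$ on $S$ for every $c$, so that $\sigma_c=\sigma$ in general. Hence $\sigma$ is a valuation, and it defines $C$ and $\chi$. Finally $\val\chi(z_1)=1$, and the residues of $\chi(z_i)/\chi(z_1)$ for $2\leq i\leq\delta$ are algebraically independent.
\end{proof}

\begin{lemma}\label{codim}
For large $m$ there is a subspace $J_m\subset k[L]$, of codimension $O(p^{2m\delta})$, on which $\nu\geq p^{m-1}/2$.
\end{lemma}

\begin{proof}
The space $Y=M/\fm^{p^{2m}}M$ has dimension $O(p^{2m\delta})$, and is a $k[L]$-module through $\iota_m$. We first show that $\nu(a)\geq p^{m-1}$ if $aY=0$.

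Put $\lambda=\iota_m(a)$ and $Z_i=\exp(p^m\ell_i)-1$. A monomial of degree $j$ in the $X_i$ is divisible by some $X^{p^m\beta}$ with $p^m|\beta|\geq j-Dp^m$. So, modulo an arbitrarily high power of $\fm$, the module $\fm^jM$ lies in the sum of the $Z^\beta M$ for such $\beta$. Now $\lambda$ commutes with the $Z_i$ modulo $\fb_m$, and $\lambda M\subset\fm^{p^{2m}}M$. Hence
$$\lambda Z^\beta M\subset\fm^{p^{2m}+p^m(|\beta|-1)}M.$$
This gives $\ord\lambda\geq p^{2m}-(D+1)p^m$, and so $\nu(a)\geq\nu_m(a)=p^{m-1}$ for large $m$.

Next we use a standard argument on locally dependent operators (cf.\ \cite{BS}). Choose $y\in Y$ with $\dim k[L]y$ maximal, and let $J_m$ be its annihilator. Let $a\in J_m$ and $y'\in Y$. If $ay'\notin k[L]y$, then $\dim k[L](y+ty')>\dim k[L]y$ for all but finitely many $t\in k$, which is impossible. So $aY\subset k[L]y$, and $a^2Y=0$. Therefore $2\nu(a)\geq p^{m-1}$.
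\end{proof}

\subsection{Interpolation on a coadjoint orbit}
Fix $\chi$ as in Lemma \ref{point}. It restricts to a continuous character $L\to1+\fm_C$ with $\val(\chi(\ell)-1)\geq1$. Define
$$\xi:L\longrightarrow\bB^{\varphi=p},\qquad\xi(\ell)=\log[\chi(\ell)].$$
Let $s$ be the rank over $\Frac\bB$ of the alternating form $\xi([\ell,\ell'])$. For $a\in k[L]$, let $\chi_a$ be the function $h\mapsto\chi(\Ad(h)a)$ on $H$.

\begin{propn}\label{interp}
There is a constant $c$ with the following property. For each $j\geq1$ there are $p^{js}$ points of $H$ and $p^{js}$ linear combinations of the functions $\chi_{[\ell]}$, with coefficients in $C$ of valuation $\geq-cjp^j$, whose matrix of values is congruent to the identity modulo $\fm_C$.
\end{propn}

\begin{proof}
We may assume $s>0$. The constants $c_1,c_2,\ldots$ below do not depend on $j$.

\emph{Step 1: coordinates on the orbit.} Choose $Y_1,\ldots,Y_s,Y'_1,\ldots,Y'_s\in L$ such that the matrix $A=(\xi([Y_i,Y'_l]))_{l,i}$ has nonzero determinant. Approximate $\det A$ by an element of $\bB^b_{\bbQ_p}$, uniformly for $\kappa\in[1,2]$. For all but countably many $\kappa$, that element has a single dominant term. Fix such a $\kappa$. Then $A$ is invertible over the completion $\bB_\kappa$ of $\bB^b_{\bbQ_p}$ for $w_\kappa$.

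Let $N\geq1$ be an integer, to be chosen below. For $u\in\bbZ_p^s$, put
$$h(u)=\exp\Big(p^N\sum u_iY_i\Big),\qquad\gamma_l(u)=\chi\big(p^{-N}(\Ad h(u)-1)Y'_l\big).$$
Since $[L,L]\subset p^2L$, we have
$$\log[\gamma(u)]=Au+\sum_{t\geq2}p^{N(t-1)}E_t(u),$$
where $E_t$ is homogeneous of degree $t$ with coefficients in the bounded set $\xi(L)$. Inverting this series for large $N$ expresses each $u_i$ as a power series in the $\log[\gamma_l(u)]$ over $\bB_\kappa$. Its coefficients in degree $t$ satisfy $w_\kappa\geq(t-1)N\kappa-c_1t$, with $c_1$ independent of $N$.

\emph{Step 2: control of denominators.} Choose $\tau\in C$ of valuation $1/2$. Let $\cA$ be the $\cO_C$-algebra of functions on $\bbZ_p^s$ generated by the $(\gamma_l-1)/\tau$. Elements of $\bbW(\cA)$ are functions with values in $\bbW(\cO_C)$. For real $b$, let $\cR_b$ be the set of $\bB_\kappa$-valued uniform limits of finite sums of terms
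\begin{equation}\label{terms}
p^i[z]\phi,\qquad i\in\bbZ,\quad z\in C^\times,\quad\phi\in\bbW(\cA),\quad i\kappa+\val z\geq b.
\end{equation}
Then $\cR_b\cR_{b'}\subset\cR_{b+b'}$, and $\cR_b$ contains the constants with $w_\kappa\geq b$.

Write $\mathsf V$ for the Verschiebung. We have $[\gamma_l]-1\in[\tau]\bbW(\cA)+\mathsf V\bbW(\cA)$ and $(\mathsf V\phi)^2=p\mathsf V(\phi^2)$. Hence $([\gamma_l]-1)^2\in\cR_{\min(1/2,\kappa)}$. The logarithmic series now gives $\log[\gamma_l]\in\cR_{-c_2}$, with $c_2$ independent of $N$. Fix $N$ as in Step 1 with $N\kappa>c_1+c_2$. Then each coordinate function $u_i$ lies in $\cR_{-c_3}$, for some $c_3>0$.

\emph{Step 3: extraction of digits.} Fix a coordinate $u_l$. Approximate it by a finite sum of terms \eqref{terms} with $b=-c_3$, up to an error with $w_\kappa>j\kappa$. The values of the error lie in
$$\mathfrak n=\bbW(\fm_C)[1/p]+p^j\bbW(C).$$
So do the values of the terms with $\val z>0$ or $i\geq j$. Each remaining term has $i\geq-i_0$ and $\val z\geq-c_3-j\kappa$, where $i_0=\lceil c_3/\kappa\rceil$.

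Choose $z_0\in C$ of valuation $c_3+j\kappa$. The sum of the remaining terms, multiplied by $p^{i_0}$, is $[z_0]^{-1}\phi$ for some $\phi\in\bbW(\cA)$. For all $u$,
$$[z_0]^{-1}\phi(u)-p^{i_0}u_l\in\bbW(C)\cap p^{i_0}\mathfrak n=\bbW(\fm_C)+p^{i_0+j}\bbW(C).$$
For $0\leq i<j$, consider the Witt component of index $i_0+i$ of $[z_0]^{-1}\phi$. It lies in $z_0^{-p^{i_0+i}}\cA$, takes values in $\cO_C$, and is congruent modulo $\fm_C$ to the $i$-th Teichm\"uller digit of $u_l$.

The characteristic function of a class in $(\bbZ/p^j)^s$ is a polynomial over $\mathbb F_p$ in these $js$ digits, of degree at most $p-1$ in each. It is therefore congruent modulo $\fm_C$ to an element of $z_1^{-1}\cA$, for some $z_1\in C$ of valuation $b_1=c_4jp^j$.

\emph{Step 4: conclusion.} The generators $(\gamma_l-1)/\tau$ of $\cA$ take values of valuation $\geq1/2$. So we may discard the monomials of degree $>2b_1$ in them without changing any value modulo $\fm_C$. What remains is a polynomial in the $\gamma_l$ with coefficients of valuation $\geq-2b_1$.

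Raise it to the power $p^N$. We have $\gamma_l(u)^{p^N}=\chi(Y'_l)^{-1}\chi_{[Y'_l]}(h(u))$, and products of functions $\chi_{[\ell]}$ are again of this form. This gives the required combinations, with $c=2p^Nc_4$. For the points, take the $h(u)$ with $u$ in a set of representatives modulo $p^j$.
\end{proof}

\begin{cor}\label{rank}
We have $s\leq2\delta$.
\end{cor}

\begin{proof}
Let $m$ be large and put $j=m-\lceil2\log_pm\rceil$, so that $cjp^j<p^{m-1}/2$. For $a\in J_m$, all values of $\chi_a$ have valuation at least $p^{m-1}/2$, because $\nu$ is invariant under $\Ad H$. So, modulo $\fm_C$, the combinations of Proposition \ref{interp} agree with elements of the $C$-span of the $\chi_a$, where $a$ runs over a basis of a complement of $J_m$. These elements are linearly independent, because their matrix of values is invertible. Lemma \ref{codim} gives $p^{js}=O(p^{2m\delta})$. Now let $m\to\infty$.
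\end{proof}

\section{The dichotomy}\label{sec:main}

\subsection{Main results}

\begin{thm}\label{gap}
Let $\pi$ be an infinite-dimensional admissible representation of $\tG$. Either $\Dim\pi\geq(2n-1)d$, or else $d$ is even and $\Dim\pi=nd$.
\end{thm}

\begin{proof}
Keep the notation of \S\ref{sec:lower}. The character $\chi$ extends uniquely to $\mathfrak g=\mathfrak{sp}_{2n}(F)$. By Lemma \ref{Vj}(2), it corresponds to the nonzero $F$-linear map $\Xi:\mathfrak g\to\bP_d$ that sends $Y$ to the character $b\mapsto\chi(bY)$. We regard $\Xi$ as a symmetric $2n\times2n$ matrix with entries in $\bP_d$. Let $o$ be the dimension of its coadjoint orbit over an algebraic closure of $\Frac\bB_F$.

The form $\xi([Y,Y'])$ is the trace of an $F$-bilinear form with values in $(F\otimes\bB)^{\varphi=p}$. On one factor of $F\otimes\bB$, this form is a nonzero constant times $\Xi([Y,Y'])$, and so has rank $o$. It has the same rank on the other factors, since $\varphi$ permutes them. Hence $s=do$, and Corollary \ref{rank} gives
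$$\delta\geq do/2.$$

The matrices of rank one form the minimal nilpotent orbit, which has dimension $2n$. Every other nonzero orbit has dimension at least $4n-2$. For nilpotent orbits this follows from the closure ordering, since the partition $(2^2,1^{2n-4})$ gives dimension $4n-2$ \cite[Chapter 6]{CM}. The centralizer of a non-nilpotent element lies in a proper Levi subgroup, and these have codimension at least $4n-2$.

Suppose now that $\delta<(2n-1)d$. Then $\Xi$ has rank one, $\delta\geq nd$, and so $n\geq2$. By the unique factorization (B3), we can write
$$\Xi=c\cdot(v_iv_l)_{i,l},\qquad v_1,\ldots,v_{2n}\in\bP_j,\quad c\in\bP_{d-2j},\quad0\leq j\leq d/2.$$
To see this, divide $\Xi$ by the greatest common divisor of its entries. The relations $\Xi_{ii}\Xi_{ll}=\Xi_{il}^2$ then force each prime to divide the nonzero diagonal entries to an even power.

Factor $c$ and the nonzero $v_i$ into elements of $\bP_1$. There are at most
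$$N=2nj+(d-2j)=d+(2n-2)j$$
factors. By Lemma \ref{Vj}(3), each is given by one coordinate in $\fm_C$. Let $C_0\subset C$ be the completed algebraic closure of the field generated over $k$ by these coordinates. Then $\Xi$ has entries in $\bP_d(C_0)$, so $\chi$ takes values in $C_0$.

The valuation on $C_0$ is nontrivial. By Abhyankar's inequality, its residue field has transcendence degree at most $N-1$ over $k$. Lemma \ref{point} now gives $\delta\leq N$. So
$$nd\leq\delta\leq d+(2n-2)j\leq nd.$$
Since $n\geq2$, this forces $d=2j$ and $\delta=nd$.
\end{proof}

\begin{thm}\label{weil}
Let $d$ be even. The representations $\omega^+$ and $\omega^-$ of $\tG$ are genuine, irreducible, admissible and supersingular, and have Gelfand--Kirillov dimension $nd$. They remain irreducible on restriction to a Borel subgroup.
\end{thm}

\begin{proof}
They are genuine by Proposition \ref{cocycle}. They are admissible of dimension at most $nd$ by Proposition \ref{adm}, and Theorem \ref{gap} shows that the dimension is exactly $nd$. The operator $\Phi$ comes from a scalar matrix in $\mathrm{GL}_n(F)$, which lies in a Borel subgroup together with $N_\s$. So Proposition \ref{irred} gives both irreducibility statements.

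By \cite[Theorem 4.13]{KP}, an irreducible admissible genuine representation that is not supersingular is induced from a parabolic subgroup $\widetilde P(\sigma)^-$. This subgroup is proper, because the Dynkin diagram is connected and the set $\Pi(\sigma)$ of \emph{loc.~cit.} never contains the long simple root. In such an induced representation, the functions vanishing at the identity form a nonzero proper subspace stable under a Borel subgroup. Hence $\omega^\pm$ are supersingular.
\end{proof}

\subsection{Corollaries}

\begin{cor}\label{parity}
Let $n\geq2$. The group $\tG$ has a nonzero admissible genuine representation of Gelfand--Kirillov dimension at most $nd$ if and only if $d$ is even.
\end{cor}

\begin{proof}
Nonzero genuine representations are infinite-dimensional, and $(2n-1)d>nd$. Apply Theorems \ref{gap} and \ref{weil}.
\end{proof}

\begin{cor}
The least Gelfand--Kirillov dimension of a nonzero admissible genuine representation of $\widetilde{\mathrm{Sp}}_4(F)$ is $2d$ if $d$ is even, and $3d$ if $d$ is odd.
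\end{cor}

\begin{proof}
It remains to attain $3d$. Induce the genuine character $\chi_\psi$ of \cite[\S2.7]{KP} from the Siegel parabolic subgroup, whose flag variety has dimension $3d$ over $\bbQ_p$.
\end{proof}

\begin{remark}
For even $d$, restricting $\omega$ to a reductive dual pair gives a candidate kernel for a mod-$p$ theta correspondence. Theorem \ref{weil} is Howe duality for the pair $(\mathrm O_1,\mathrm{Sp}_{2n})$; we do not treat other pairs. We also do not classify the irreducible representations of dimension $nd$. For odd $d$ and $n\geq3$, our results place the least dimension of a genuine representation between $(2n-1)d$ and $n(n+1)d/2$, the upper bound coming from the Siegel parabolic subgroup.
\end{remark}

\end{document}
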